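# Proof of the Erdőtarcsa Conjecture and of the Boltzmann–Sinai Ergodic Hypothesis for Hard Balls in a Box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the billiard flow in a connected component of a flat torus from which finitely many convex cylinders have been removed. We prove that the flow is ergodic if and only if the base spaces of the cylinders admit no orthogonal splitting, and that it is then completely hyperbolic and Bernoulli. This is the Erdőtarcsa conjecture of Simányi and Szász. It yields the Bernoulli property for any number of hard balls with a common radius and arbitrary masses in a rectangular box, provided that the collision graph is connected. It also yields this property for balls of arbitrary radii and masses on any flat torus, at any density.

Primary subject classification: 37C83. Secondary: 37D25, 37A25.

## §1. Introduction

In Sinai's formulation, the ergodic hypothesis asserts that a gas of $N$ elastic hard balls on a torus is ergodic once its trivial first integrals are fixed. It was proved for two disks in [Sin(1970)] and for two balls in [S-Ch(1987)]. The latter paper introduced the Theorem on Local Ergodicity, which was refined in [K-S-Sz(1990)] and [B-Ch-Sz-T(2002)]. Simányi proved the ergodicity of $N$ disks for almost every choice of the masses and the radius [Sim(2003)], and extended this to all dimensions [Sim(2004)]. He then removed the exceptional parameters in [Sim(2009)] and [Sim(2013)]. These theorems are stated for a common radius, the standard torus, and a connected configuration space.

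Much less is known when the container has walls. Ergodicity was proved for two balls in a box [Sim(1999)] and for two disks in integrable polygons [B-T(2004)]. For $N$ identical balls in a box with a connected collision graph, Smirnov [Sm(2026)] showed that every first integral polynomial in the momenta is a polynomial in the energy. We know of no earlier ergodicity theorem for three or more balls in a rectangular box.

Both kinds of gas lead to *cylindric billiards*, in which a point moves on a flat torus among cylindric scatterers. Such a billiard is called *transitive* if the base spaces of its cylinders admit no orthogonal splitting; precise definitions are in §2. The Erdőtarcsa conjecture [S-Sz(2000)] says that transitivity is equivalent to ergodicity. Partial results cover orthogonal cylinders [Sz(1994)], systems with disjoint cylinders [Sim(2002-B)], and the hyperbolicity of "transverse" systems [Sim(2002-A)].

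Our main result settles the conjecture.

**Theorem.** *The billiard flow of a cylindric table is ergodic if and only if the table is transitive. In that case the flow is completely hyperbolic and Bernoulli.*

**Corollary 1.** *Consider $N\ge2$ hard balls with a common radius and arbitrary masses in a rectangular box in $\mathbb R^\nu$, $\nu\ge2$. Fix the energy and a connected component of the interior of the configuration space. Join two balls by an edge if they can touch, within this component, with no other contact present. The flow is ergodic if and only if this collision graph is connected, and it is then Bernoulli. The graph is connected whenever the configuration space is.*

**Corollary 2.** *Consider $N\ge2$ hard balls with arbitrary radii and masses on any flat torus of dimension $\nu\ge2$. Fix the energy, set the total momentum to zero, and factor out uniform translations. The flow is Bernoulli on every connected component of the interior of the configuration space.*

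The proof is an induction on the dimension of the table. The induction step has three parts.

**Step I.** Non-transitive sub-billiards cannot avoid a ball. This gives hyperbolicity. It also shows that, almost everywhere on a singularity manifold, the neutral vectors are tangent to that manifold (§§4–5).

**Step II.** This tangency makes the flux of singularities through long, thin pencils of trajectories small (§6).

**Step III.** The set where an invariant function is not locally constant is the closure of a union of hypersurfaces, and these are defined by the velocity alone (§§7–8). The function is therefore independent of the position, and transitivity makes it constant.

**Remark 1.** The cylinders may overlap or touch, and cusps are allowed. Their bases need not be round; convex algebraic bases appear in the form of the conjecture stated in [B-T(2004)].

**Remark 2.** We use neither the Chernov–Sinai Ansatz nor the Theorem on Local Ergodicity. The tangency in Step I replaces the Ansatz. For planar billiards the Ansatz was removed in [Ch-Sim(2010)].

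**Remark 3.** Several ideas come from earlier work.

- The use of sub-billiards and Baire category follows [Sim(1992)] and [Sim(2003)]. The sign of $Q$ on normal vectors is taken from §7 of the latter.
- Key Lemma 5.2 is a version of Key Lemma 3.19 of [Sim(2002-A)], with a different proof.
- The summation over returns in Proposition 7.3 is that of [S-Ch(1987)], and §8 adapts the layer argument of [Sim(2009)].
- Sub-lemma 4.2 is a standard martingale argument of Wiener–Wintner type.
- Proving independence of the position first is also the plan of [Sm(2026)] and, for triangles, of [OAI(2026)]. Their methods differ from ours.

The prerequisites are in §2. In §3 we prove the Theorem from the results of §§4–8, and §9 contains two concluding remarks.

## §2. Prerequisites

### 2.1 Cylindric billiards

Fix a lattice $\mathcal L\subset\mathbb R^d$, $d\ge2$. Let $L$ be a subspace with $\dim L\ge2$ such that $L^\perp$ is spanned by lattice vectors. Let $D\subset L$ be a bounded open convex set whose boundary is semi-algebraic, real analytic, and has positive definite second fundamental form. A ball is the main example. We call $D+L^\perp$ a *cylinder* with *base space* $L$.

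Take finitely many cylinders $K_i$ with base spaces $L_i$. The lattice translates of $K_i$ are the *scatterers of type $i$*. Fix a connected component $\tilde\Omega$ of the complement of their closures. Its image $\Omega$ in $\mathbb R^d/\mathcal L$ is a *cylindric table*. We lift trajectories to $\tilde\Omega$ without comment.

The *corner set* $\Gamma$ consists of the points of $\partial\Omega$ lying on two different scatterers. By analyticity, $\dim\Gamma\le d-2$. A type is *active* if it contributes to $\partial\Omega\setminus\Gamma$. Since $\Gamma$ separates no connected open set, deleting the inactive types does not change $\Omega$. We assume that all types are active.

The billiard flow $S^t$ acts on $M=\Omega\times\mathbb S^{d-1}$ and preserves the Liouville measure $\mu$. A collision is *regular* if it is not tangential and occurs outside $\Gamma$. A trajectory is regular if all its contacts with $\partial\Omega$ are regular collisions. Collisions do not accumulate in finite time [B-F-K(1998)]. For a fixed finite collision sequence, the flow is analytic and semi-algebraic.

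A *thin* set is a semi-algebraic set of positive codimension. Where measurability is not evident, measure means outer measure. The letter $C$ denotes varying constants.

### 2.2 Transitivity and sub-billiards

Let $I$ be a set of types. Join $i,i'\in I$ if $L_i$ and $L_{i'}$ are not orthogonal. The connected components of this graph span mutually orthogonal subspaces $E_1,\dots,E_k$. Let $E_0$ be the orthogonal complement of their sum, and write $v=v_0+v_1+\dots+v_k$ accordingly.

We call $I$ *transitive* if $E_1=\mathbb R^d$. The table is transitive if the set of all its types is. Let $G_I$ be the group generated by the groups $SO(L_i)$, $i\in I$. By §3 of [S-Sz(2000)], its orbits are the sets on which $v_0$ and the speeds $a_j=|v_j|$, $j\ge1$, are fixed.

Deleting the types outside $I$ gives a *sub-billiard*. Its component containing $\tilde\Omega$ is a product
$$\tilde\Omega_I=\tilde\Omega_1\times\dots\times\tilde\Omega_k\times E_0 .$$
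The motions in the factors are independent. If all $a_j>0$, a phase point is described by the unit speed phase points $y_j=(q_j,v_j/a_j)$ and the *parameters* $(a,q_0,v_0)$.

Each $E_j^\perp$ is spanned by lattice vectors, so the projection of $\mathcal L$ to $E_j$ is a lattice. Choose in it a sublattice $\mathcal L_j\subset\mathcal L+E_0$ of finite index. The image $\Omega_j$ of $\tilde\Omega_j$ in $E_j/\mathcal L_j$ is a transitive cylindric table.

Suppose that $\Omega$ is transitive and $I$ is not. Then all $\dim E_j<d$ for $j\geq 1$, and some active type lies outside $I$. Hence some ball, of radius $3h$ say, lies both in $\tilde\Omega_I$ and in a deleted scatterer. The *hole* $H_I$ is the union of the lattice translates of the concentric ball of radius $h$. No trajectory of $\Omega$ comes within $2h$ of $H_I$.

### 2.3 Hard ball systems

We check here that the corollaries follow from the Theorem. Give $\mathbb R^{\nu N}$ the mass metric, and let $\mathcal Z$ be the subspace of zero total momentum. The cylinder describing the overlap of balls $i$ and $j$ has the base space
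$$L_{ij}=\{v\in\mathcal Z:\ v_l=0\text{ for }l\ne i,j\}.$$
Along the edges of a connected graph, these spaces span $\mathcal Z$ and admit no orthogonal splitting.

On a torus, the reduced system is a cylindric billiard with tangent space $\mathcal Z$. The active pairs form a connected graph. Otherwise one group of balls could be translated freely without leaving $\Omega$, and this would produce an overlap. Corollary 2 follows.

In a box, all centers range over one smaller box. Unfold it to a torus by reflections in its faces. The distance of two folded points is the least distance between their images under the reflection group. So the gas is a factor of the cylindric billiard with scatterers $|q_i-gq_j|<2r$, where $g$ runs over the coordinate sign changes. Take an unfolded component containing the given one.

If the collision graph is connected, $\mathcal Z$ lies in one block $E_1$. For each direction $l$, translate all the balls in that direction until some ball $i$ touches a wall. The unfolded component is then invariant under the reflection $\sigma$ of the coordinate $q_{i,l}$, so $\sigma\mathcal Z$ also lies in one block. Since $\nu\ge2$, we have $\sigma\mathcal Z\cap\mathcal Z\neq0$, and this block is $E_1$. Thus $E_1$ contains the $q_{i,l}$-axis. These $\nu$ axes and $\mathcal Z$ span $\mathbb R^{\nu N}$, so the table is transitive. Factors of Bernoulli flows are Bernoulli.

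If the graph is disconnected, the energy of each cluster is conserved. If the configuration space is connected, the graph is nonempty and invariant under relabeling, hence complete. Corollary 1 follows.

### 2.4 Jacobi fields and neutral vectors

Vary a regular trajectory, and put $J=\delta q$, $J'=\delta v$. The product $\langle J,v\rangle$ is constant and can be removed by a time shift. A *Jacobi field* will always satisfy $J\perp v$.

Between collisions $J''=0$. At a collision, let $\mathbf n$ be the unit normal pointing into $\Omega$, let $c=|\langle v,\mathbf n\rangle|$, let $R$ be the reflection, and let $\mathcal K$ be the second fundamental form. The time, point and normal of the collision vary by
$$\delta t=\langle J^-,\mathbf n\rangle/c,\qquad \delta p=J^-+\delta t\,v^-,\qquad \delta\mathbf n=\mathcal K\,\delta p,$$
and
$$J^+=RJ^-,\qquad J'^+=RJ'^--2\langle v^-,\delta\mathbf n\rangle\mathbf n+2c\,\delta\mathbf n. \tag{2.1}$$
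The infinitesimal Lyapunov function $Q=\langle J,J'\rangle$ has derivative $|J'|^2$ between collisions. At a collision it jumps by
$$g=2c\langle\mathcal K\delta p,\delta p\rangle\ge c\,|\delta\mathbf n|^2/C. \tag{2.2}$$
Thus $Q$ is non-decreasing and $|J|$ is convex in time. The form $\omega(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle$ is conserved.

A vector $e$ is *neutral* for a trajectory segment if, when carried along by the reflections, it satisfies $P_{L_i}e\in\mathbb R\,P_{L_i}v$ at every collision, where $i$ is the type of that collision. Small translations by a neutral vector preserve the velocity history, and hence the neutral space. The Jacobi fields with $Q\equiv0$ are exactly the neutral vectors orthogonal to $v$.

We write $\mathcal N^{[a,b]}$ for the neutral space of the time interval $[a,b]$. A segment is *sufficient* if its neutral space is $\mathbb Rv$. For a segment using only types in $I$, the space
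$$\mathcal N_I=E_0\oplus\mathbb Rv_1\oplus\dots\oplus\mathbb Rv_k$$
is always neutral.

The *normal* of a locally flow-invariant hypersurface of $M$ is the Jacobi field $\eta$, unique up to a factor, for which the tangent space is the kernel of $\omega(\eta,\cdot)$.

### 2.5 Singularities

Let $\mathcal C$ be the closure of the set of pairs $(p,v)\in\partial\Omega\times\mathbb S^{d-1}$ of the following two kinds:

- $p\notin\Gamma$ and $v$ is tangent to $\partial\Omega$ at $p$;
- $p\in\Gamma$ and $p-tv\in\Omega$ for small $t>0$.

We call its members *contact elements*. The set $\mathcal C$ is compact and semi-algebraic, of dimension at most $2d-3$. Let $\sigma$ be its $(2d-3)$-dimensional Hausdorff measure. Outside a subset of smaller dimension, a contact element is *simple*, meaning that one of the following holds.

(t) $p\notin\Gamma$, and $v$ is tangent to the scatterer but not orthogonal to its base space.

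(c) $\Gamma$ is a $(d-2)$-manifold near $p$, the vector $v$ is not tangent to $\Gamma$, and $v$ points strictly into every scatterer through $p$.

Near a simple element, the lines of contact elements form a hypersurface $\{\Phi=0\}$ in the space of oriented lines, with $\Phi$ a submersion. In case (t) we take for $\Phi$ the signed depth to which the line penetrates the scatterer. For lines that hit the scatterer, $c^2/\Phi$ then extends continuously to $\{\Phi=0\}$ with positive values. We also regard $\Phi$ as a function of phase points.

Rotating a line about $p$ does not change $\Phi$ to first order. So the normal of $\{\Phi=0\}$ vanishes at the moment of contact, and it has $Q<0$ at all earlier times. This proves:

**(2.3)** *The points with a singular future form a countable union of thin manifolds, and the hypersurfaces among them have normals with $Q<0$. For a singular past the sign is $Q>0$.*

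In particular, on a flow-invariant hypersurface whose normal has $Q\ge0$, almost every point is future-regular.

### 2.6 Quoted results

**(A) Coverings** [Y-C(2004), Chapter 5]. Let $X$ be a bounded semi-algebraic set with $\dim X\le m$. As $r\to0$, it can be covered by $C(\mathcal H^m(X)+o(1))r^{-m}$ balls of radius $r$, where $C$ depends only on the ambient dimension. Its intersection with a ball of radius $R\ge r$ can be covered by $C_X(R/r)^m$ such balls.

**(B) Pesin theory.** After adding transparent walls, the collision map is semi-algebraic and has bounded return time. The Łojasiewicz inequality and (A) give the polynomial bounds required in [K-S(1986)].

Suppose that almost every orbit is sufficient. Then the flow is completely hyperbolic [S-Ch(1987)], [L-W(1995)]. For almost every $y$, the regular orbits approaching that of $y$ exponentially, after a time shift, form its $d$-dimensional weak stable manifold. These manifolds are absolutely continuous [K-S(1986)]. Hopf's argument therefore gives the following for any invariant function $f$. Outside a null set, $f(y)=f(y')$ whenever the weak stable manifold of $y$ meets the weak unstable manifold of $y'$ transversally.

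**(C) Mixing.** An ergodic, completely hyperbolic billiard flow as in (B) is a K-flow. This follows from the contact form argument of [Sin(1970)] and [K-B(1994)]; see also Remark 1.3 of [Sim(2009)]. It is then Bernoulli [C-H(1996)], [O-W(1998)].

**(D) Bounded variation** [A-F-P(2000), Chapter 3]. If $f$ has bounded variation, then $Df$ vanishes on sets of zero codimension-one Hausdorff measure. The restriction of $Df$ to a $C^1$ hypersurface is normal to it.

## §3. The Inductive Proof of the Theorem (Using the Results of §§4–8)

If $\Omega$ is not transitive, one of $v_0,|v_1|,\dots,|v_k|$ is a non-constant first integral.

From now through §8, assume that $\Omega$ is transitive and that the Theorem holds in all dimensions less than $d$. For $d=2$ this assumption is empty. Everything proved for $\Omega$ under this assumption also applies to the factors $\Omega_j$.

Let $f$ be the indicator of an invariant set. Its *separating set* $B\subset M$ consists of the points near which $f$ is not almost everywhere constant. This set is closed, and it is invariant along regular orbit segments. Off $B$ we use the locally constant version of $f$. Let $B^*$ be the set of points near which $B$ is an analytic, semi-algebraic hypersurface.

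The following three statements are proved in §5, §7 and §8, respectively.

**Proposition 3.1.** *Almost every orbit is sufficient.*

**Proposition 3.2.** *The set $B^*$ is dense in $B$.*

**Proposition 3.3.** *The normal $\eta$ of $B^*$ satisfies $\eta'=0$ everywhere.*

**Proof of the Theorem.** By Proposition 3.3, near each point of $B^*$ we have $B=O\times X$. Here $O\subset\Omega$ is open and $X$ is a connected analytic hypersurface of $\mathbb S^{d-1}$ with normal $\eta$. Let $Y$ be the Zariski closure of $X$. By (2.3), almost every point of $O\times X$ is future-regular. Let $I$ be the set of all types hit by the forward orbits of these points.

Follow one such orbit. At a collision of type $i$ we have $\eta'=0$ on both sides, so $\eta$ is neutral. It is therefore orthogonal to $\xi v$ for every $\xi\in\mathfrak{so}(L_i)$. Hence the incoming hypersurface of velocities is tangent to the rotations of $L_i$. By Lemma 5.1, its Zariski closure is $SO(L_i)$-invariant and equals that of the outgoing hypersurface. It follows that $Y$ is $G_I$-invariant. Since $\dim Y=d-2$, the set $I$ is not transitive.

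We claim that $X\subset Z_I$, where $Z_I$ is the closed null set of Lemma 4.1. If not, choose $v\in X\setminus Z_I$ near which $X=Y$. Near $v$, the set $X$ is a union of pieces of $G_I$-orbits. So $O\times X$ is locally the product of an open set of tuples $(y_1,\dots,y_k)$ and a manifold of parameters. By Lemma 4.1, the sub-billiard orbit of almost every point of this product enters $H_I$. These orbits are also orbits of $\Omega$, which is impossible.

Let $Z$ be the union of the finitely many sets $Z_I$. By Proposition 3.2, $B\subset\Omega\times Z$. Since $\Omega$ is connected, $f(q,v)=\varphi(v)$ for $v\notin Z$.

The collision law gives $\varphi\circ R_{\mathbf n}=\varphi$ almost everywhere, for all $\mathbf n$ in an open subset of the unit sphere of each $L_i$. Products of these reflections generate $SO(L_i)$. By transitivity, $\varphi$ is constant. So the flow is ergodic, and Proposition 3.1 with (B) and (C) gives the rest. ∎

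## §4. Non-Existence of the Separating Set. Part A: Sub-billiards Enter the Hole

**Lemma 4.1.** *Let $I$ be non-transitive. There exist a thin, closed, $G_I$-invariant cone $Z_I\subset\mathbb R^d$, containing the sets $\{v_j=0\}$ for $j\ge1$, and a full measure set $\mathcal Y$ of tuples $(y_1,\dots,y_k)$, with the following property. The forward sub-billiard orbit of every point with tuple in $\mathcal Y$ and velocity outside $Z_I$ enters $H_I$.*

It is important that $\mathcal Y$ does not depend on the parameters. This uniformity comes from the next statement.

**Sub-lemma 4.2.** *Let $u$ be a bounded function orthogonal to the Pinsker algebra of the time-one map of a probability preserving flow. Let $\lambda$ range over a compact subset of a Euclidean space. Suppose that $|w_\lambda(t)|\le1$ and $|w_\lambda(t)-w_{\lambda'}(t)|\le C(1+t)|\lambda-\lambda'|$. Then, for almost every $y$,*
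$$\lim_{T\to\infty}\ \sup_\lambda\Big|\frac1T\int_0^Tw_\lambda(t)\,u(S^ty)\,dt\Big|=0 .$$

**Proof.** By the Rokhlin–Sinai theorem [R-S(1961)], there is a filtration, shifted by $S^1$, that increases from the Pinsker algebra to the full algebra. Hence $u=u'+u''$, where $u'$ is a finite sum of bounded martingale differences and $\|u''\|_1$ is as small as we wish.

For $u'$ and integer $T$, write the integral as
$$\int_0^1\sum_{n<T}w_\lambda(n+s)\,u'(S^{n+s}y)\,ds .$$
Burkholder's inequality bounds its $L^p$ norm by $C_pT^{1/2}$ for every finite $p$. It suffices to consider a $T^{-2}$-net of values of $\lambda$, which has polynomially many points. For large $p$, the Borel–Cantelli lemma proves the claim for $u'$. By Birkhoff's theorem, the contribution of $u''$ is bounded in the limit by a function of $L^1$ norm $\|u''\|_1$. ∎

**Proof of Lemma 4.1.** Along a sub-billiard orbit, a character $e^{i\langle\chi,q\rangle}$ of the torus is a constant multiple of
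$$e^{i\langle\chi_0,v_0\rangle t}\prod_{j=1}^ku_j(a_jt),\qquad u_j(t)=e^{i\langle\chi_j,q_j(t)\rangle},$$
where $q_j(t)$ is the lifted trajectory of $y_j$. By the induction hypothesis, the flows of the tables $\Omega_j$ are K-flows.

If $\chi_0=0$, then $u_j$ comes from a function on $\Omega_j$. The Pinsker part of this function is its mean value.

If $\chi_0\neq0$, then $u_j$ comes from the fiber coordinate $\zeta$ of a circle extension of the flow of $\Omega_j$. Let $\zeta^0$ be the Pinsker part of $\zeta$. Rotations of the fiber commute with the flow, so $\zeta^0$ is $\zeta$ times a function on the base. Thus $(\zeta^0\circ S^t)\overline{\zeta^0}$ is a Pinsker-measurable function on the base, and so it is constant. Hence $\zeta^0$ is zero or an eigenfunction. Denote its frequency by $\omega_j(\chi)$, with the value $0$ if $\zeta^0=0$.

Apply Sub-lemma 4.2 to one factor at a time, with the orbits in the other factors fixed. For almost every tuple, and for all parameters at once, we may replace every $u_j$ by its Pinsker part without changing the limit of the time average. This limit is the product of the mean values if $\chi_0=0$. It is zero if $\chi_0\ne0$, unless
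$$\langle\chi_0,v_0\rangle+\sum_j\omega_j(\chi)|v_j|=0. \tag{4.3}$$

Apart from these resonances, the limit is therefore the integral of the character against one probability measure $m$. This measure is obtained from the volume on $\prod_j\Omega_j$ by averaging over the subtorus of $E_0$, and it charges the hole.

Choose a continuous function $0\le\psi\le1_{H_I}$ with $m(\psi)>0$. Approximate it within $m(\psi)/3$ by a trigonometric polynomial. Let $Z_I$ consist of the sets $\{v_j=0\}$ and of the cones (4.3) for the finitely many characters of this polynomial with $\chi_0\neq0$. Outside $Z_I$, the lower time average of $\psi$ is positive. ∎

## §5. Non-Existence of the Separating Set. Part B: Neutral Vectors

**Lemma 5.1.** *Let $X^-$ and $X^+$ be connected, analytic, semi-algebraic submanifolds of $\mathbb S^{d-1}$ of equal dimension. Let $\dim L\ge2$. Suppose that $X^-$ is tangent to the rotations of $L$ and that $X^+\subset O(L)X^-$. Then $X^-$ and $X^+$ have the same Zariski closure, and it is $SO(L)$-invariant.*

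**Proof.** The Zariski closure $Y$ of $X^-$ is irreducible, of dimension $\dim X^-$. Let $v\in X^-$ and $\xi\in\mathfrak{so}(L)$. A polynomial vanishing on $X^-$ vanishes at $e^{s\xi}v$ for small $s$, hence for all $s$. So $Y$ is $SO(L)$-invariant. The groups $SO(L)$ and $O(L)$ have the same orbits, so $X^+\subset Y$. Equality of dimensions makes $X^+$ Zariski dense in $Y$. ∎

**Key Lemma 5.2.** *Suppose that the future of $x$ is regular, hits every type in $I$ infinitely often, and hits no other type. Then, for all large non-collision times $T$, we have $\mathcal N^{[0,T]}=\mathcal N_I$ near $x$ outside a thin set.*

**Proof.** By analyticity, $\dim\mathcal N^{[0,t]}$ takes its minimum near $x$ outside a thin set. This minimum does not increase with $t$. So it has a constant value $\kappa$ for $t\ge t_1$. Let $T$ be so large that all types in $I$ are hit during $(t_1,T)$.

Take a point near $x$ with $\dim\mathcal N^{[0,t_1]}=\kappa$. Fix its velocity and vary its position in a small ball. The resulting Jacobi fields have $J'(0)=0$. They form a Lagrangian space, and $|J|$ does not decrease. Hence $J'(t)=A_tJ(t)$ for a symmetric operator $A_t$ on $v(t)^\perp$, whose kernel consists of the transported neutral vectors.

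For $t\in[t_1,T]$, the velocities at time $t$ therefore fill a manifold $X_t$ of dimension $d-\kappa$. Its tangent space is the orthogonal complement of the transported neutral space.

No collision in $(t_1,T)$ reduces the neutral space. Just before a collision of type $i$, every neutral vector is thus orthogonal to $\mathfrak{so}(L_i)v$, and $X_t$ is tangent to the rotations of $L_i$. By Lemma 5.1, all the $X_t$ have the same Zariski closure, and it is $G_I$-invariant. Consequently
$$d-\kappa\ge\sum_{j\ge1}(\dim E_j-1)=d-\dim\mathcal N_I .$$
Since $\mathcal N_I$ is neutral, equality holds. ∎

Call $x$ *generic* if its whole orbit is regular and, for all rational non-collision times $a<b$:

- $\dim\mathcal N^{[a,b]}$ is locally constant at $x$;
- the velocity at time $a$ lies in none of the sets $Z_I$.

The non-generic points are covered by countably many thin sets. Let $x$ be generic, and let $I$ be the set of types it hits infinitely often in the future. Key Lemma 5.2 gives
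$$\mathcal N^{[a,\infty)}(x)=\mathcal N_I\quad\text{for all large rational non-collision times }a. \tag{5.3}$$

**Proof of Proposition 3.1.** By Lemma 4.1, the set $I$ is transitive for almost every $x$. Then $\mathcal N_I=\mathbb Rv$, and (5.3) applies. ∎

The next lemma is our substitute for the Ansatz.

**Lemma 5.4.** *Let $\Sigma$ be a locally flow-invariant, semi-algebraic hypersurface. For almost every future-regular $x\in\Sigma$, every vector $e$ that is neutral for the whole future satisfies $(e,0)\in T_x\Sigma$. The same holds for the past.*

**Proof.** Suppose that this fails on a set $F$ of positive area. Pass to a subset and apply the flow. We may then assume that all points of $F$ satisfy the hypothesis of Key Lemma 5.2 with the same $I$, and that they lie in one neighborhood where its conclusion holds with the same $T$.

Near almost every $y\in F$, the spaces $\mathcal N^{[0,T]}$ form a smooth bundle over $\Sigma$. This bundle has a section transversal to $\Sigma$. Translations along the section fill an open subset of $M$ and preserve the neutral space. Hence $\mathcal N^{[0,T]}(y)=\mathcal N_I$.

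So one of the fields $(v_j,0)$ with $j\ge1$, or a constant field $(e_0,0)$ with $e_0\in E_0$, is transversal to $\Sigma$ on a subset of $F$ of positive area. If $I$ is transitive, this contradicts the flow-invariance of $\Sigma$.

Otherwise, small translates of this subset along the field fill a set of positive measure. These translations are symmetries of the sub-billiard, and they move each trajectory by less than $h$. So the translated orbits miss $H_I$, contrary to Lemma 4.1. ∎

## §6. Non-Existence of the Separating Set. Part C: The Flux of Singularities

**Definition 6.1.** Let $x$ be future-regular. A *$\rho$-pencil at $x$ of duration $\tau$* is a smooth family of regular trajectories $\gamma_s$ on $[0,\tau]$, $0\le s\le1$, such that:

- $\gamma_0$ is the trajectory of $x$;
- all $\gamma_s(\tau)$ are the same point of $\Omega$;
- the fields $J_s=\partial_s\gamma_s$ satisfy $\int_0^1|J_s(0)|\,ds\le\rho$.

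A *$\rho$-companion* of $x$ is a locally uniform limit of members of $\rho$-pencils at $x$, whose durations are all equal or tend to infinity. It is *singular* at time $u$ if it is not a regular trajectory near $u$. Let $\mathcal S(\rho,T)$ be the set of points having a $\rho$-companion that is singular at some time in $[T,T+1]$.

Along a pencil $J_s(\tau)=0$. So $Q\le0$ and $|J_s|$ is non-increasing. In particular, companions stay within $\rho$ of $\gamma_0$.

**Proposition 6.2.** *For $T\ge2$ we have $\mu(\mathcal S(\rho,T))\le C\rho$. Moreover,*
$$\lim_{T\to\infty}\ \limsup_{\rho\to0}\ \rho^{-1}\mu(\mathcal S(\rho,T))=0 .$$

**Proof.** Put $\Delta=[T-1,T+2]$. By the invariance of $\mu$, the estimates in $1^\circ$–$4^\circ$ do not depend on $T$.

**$1^\circ$ Lines near contact elements.** A line is *$\rho$-adjacent* to $(p,v)\in\mathcal C$ if it passes within $\rho$ of $p$ and its direction is within $\sqrt\rho$ of $v$. Let $G\subset\mathcal C$ be semi-algebraic. Define $A(G,\rho)$ as the set of points whose trajectory has, during $\Delta$, a free segment that comes within distance $1$ of $p$ and lies on a line $\rho$-adjacent to $(p,v)$, for some $(p,v)\in G$. We claim that
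$$\mu(A(G,\rho))\le C\rho\,(\sigma(G)+o(1))\qquad(\rho\to0). \tag{6.3}$$

By (A), we can cover $G$ by $C(\sigma(G)+o(1))\rho^{-(2d-3)/2}$ balls of radius $\sqrt\rho$. Consider the lines adjacent to elements of one ball. Their directions fill a set of measure at most $C\rho^{(d-1)/2}$.

For tangential elements, the lines meet a slab of thickness $C\rho$ and width $C\sqrt\rho$, at an angle at most $C\sqrt\rho$. For corner elements, they meet one of $C\rho^{-(d-2)/2}$ balls of radius $C\rho$, again by (A). In both cases, the lines of a given direction have a cross-section of volume at most $C\rho^{d/2}$.

So the set of all adjacent lines has measure at most $C\rho(\sigma(G)+o(1))$. In a bounded region, each line contains boundedly many free segments. The measure on lines is the flux of $\mu$, and (6.3) follows.

**$2^\circ$ Discarded points.** Fix $0<\varepsilon\le1$ and let $\rho$ be small. Let $W$ be the sum of $1/c$ over the collisions during $\Delta$. We discard $x$ in each of three cases:

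(a) $W>1/\rho$;

(b) the trajectory stays within $\rho$ of $\partial\Omega$ throughout $[T-1,T-\frac12]$ or throughout $[T+1,T+2]$;

(c) $x\in A(\mathcal C,4\varepsilon\rho)$.

The flux measure on the boundary is $c\,dq\,dv$. So $W$ is integrable, and (a) has measure $o(\rho)$.

For (b), note that the $\rho$-neighborhood of $\partial\Omega$ has measure $O(\rho)$. Outside an arbitrarily small proportion of it, the point is at a definite distance from $\Gamma$ and moves at a definite angle to the wall. It then leaves the neighborhood in time $O(\rho)$. So (b) also has measure $o(\rho)$.

By (6.3), case (c) has measure at most $C\varepsilon\rho$. It includes all points having a collision with $c<\sqrt{\varepsilon\rho}$ during $\Delta$.

**$3^\circ$ Estimates along a pencil.** Let $x\in\mathcal S(\rho,T)$ not be discarded. Choose $a\in[T-1,T-\frac12]$ and $b\in[T+1,T+2]$ at which $\gamma_0$ is more than $\rho$ away from $\partial\Omega$. If the duration is $\tau\le T+2$, take $b=\tau$ instead. All members of a pencil have the same collision sequence in $(a,b)$. Denote the cosines of these collisions by $c_i(s)$.

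Stop the pencil at the first $s$, if any, at which some $c_i(s)=c_i(0)/2$. Up to that point, $\sum_i1/c_i(s)\le2/\rho$.

Since $Q$ is non-positive and non-decreasing, $-Q(a)\le|J_s(0)|^2/(2a)$. Therefore
$$\int_a^b|J_s'|^2dt+\sum_ig_i\le|J_s(0)|^2 .$$
So $|J_s'|\le C|J_s(0)|$ at some time in $[a,b]$. By (2.1) and (2.2), the jump of $|J_s'|$ at a collision is at most $C(g_i/c_i)^{1/2}$. The Cauchy–Schwarz inequality gives
$$|J_s'|\le C\rho^{-1/2}|J_s(0)|\quad\text{on }[a,b]. \tag{6.4}$$

We also have $|\delta t|+|\delta\mathbf n|\le C|J|/c$ and $|\delta c|\le|J'|+|\delta\mathbf n|$. Integrating in $s$, we find that along the stopped pencil:

- the direction of each segment varies by at most $C\sqrt\rho$;
- the collision times and the cosines vary by at most $C\sqrt{\rho/\varepsilon}$;
- if $u$ is within $C\sqrt{\rho/\varepsilon}$ of the time interval of a segment, the time-$u$ point of its extended line varies by at most $C\rho/\sqrt\varepsilon$.

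The last bound holds because this point has derivative $J(u')+(u-u')J'$, with $u'$ in the time interval of the segment.

**$4^\circ$ The contact element of $x$.** There are two cases.

Suppose that one of the pencils is stopped. The collision that stops it has $c_i(s)\le C\sqrt{\rho/\varepsilon}$. Let $\xi\in\mathcal C$ consist of its collision point and the normalized tangential part of its incoming velocity.

Suppose that no pencil is stopped. On $[a,b]$, the singular companion is a limit of broken lines with a fixed number of segments. At its first singular time in $(a,b)$, it hits $\Gamma$ or is tangent to a scatterer. Let $\xi\in\mathcal C$ consist of its position and incoming velocity at that time.

In both cases denote the relevant time by $u$. By $3^\circ$, the corresponding segment of $\gamma_0$ lies on a line that is $(C\rho/\varepsilon)$-adjacent to $\xi$. Taking $\varepsilon=1$ in $2^\circ$ and using (6.3), we obtain the first assertion.

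**$5^\circ$ Most contact elements do not occur.** Let $\xi_0=(p,v)$ be simple, with defining function $\Phi$. Put $x_0=(p-\ell v,v)$, where $\ell<1$ is so small that the backward ray from $p$ stays in $\Omega$ for length $3\ell$. By (2.3) and Lemma 5.4, for almost every $\xi_0$ the past of $x_0$ is regular and its neutral vectors annihilate $d\Phi$.

Fix such an element and a number $\kappa>0$. We claim that there are $t_0$ and a neighborhood of $x_0$ in which
$$|d\Phi(J(0),J'(0))|\le\kappa|J(-t_0)|\quad\text{whenever }Q(0)\le0. \tag{6.5}$$
Suppose not. Take counterexamples with $t_0\to\infty$, base points tending to $x_0$, and $|J(-t_0)|=1$. They satisfy $|J|\le1$ on the last free flight, so $J'(0)$ is bounded. A limit field is bounded and non-increasing in norm on the whole past of $x_0$, and has $|d\Phi(J(0),J'(0))|\ge\kappa$. By convexity its norm is constant. So it is neutral, a contradiction.

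Now suppose that the element $\xi$ of $4^\circ$ lies in a small ball about $\xi_0$, that $T\ge t_0+2$, and that $\rho$ is small. By $3^\circ$, all members of the relevant pencils lie in the neighborhood of (6.5) at time $u-\ell$. Hence $\Phi$ varies by at most $\kappa\rho$ along these pencils.

In the stopped case the cosine is halved, so $\Phi$ drops to at most half of its initial value. In the other case $\Phi$ tends to zero. In both cases $|\Phi(\gamma_0)|\le2\kappa\rho$. Since $\Phi$ is a submersion, a small enough $\kappa=\kappa(\xi_0,\varepsilon)$ forces $x\in A(\mathcal C,\varepsilon\rho)$. Such points were discarded.

Finitely many of these balls cover $\mathcal C$ except for a semi-algebraic set $G$ with $\sigma(G)<\varepsilon^2$. For large $T$ and small $\rho$, every undiscarded point of $\mathcal S(\rho,T)$ thus lies in $A(G,C\rho/\varepsilon)$. By $2^\circ$ and (6.3),
$$\mu(\mathcal S(\rho,T))\le C\varepsilon\rho+o(\rho). \qquad ∎$$

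## §7. Non-Existence of the Separating Set. Part D: Stable Leaves

### The stable space

Let $x$ be future-regular and $e\perp v$. By convexity, no nonzero Jacobi field vanishes twice. So for each non-collision time $\tau>0$ there is a unique field with $J(0)=e$ and $J(\tau)=0$.

Suppose that two fields have $J(0)=e$ and $|J(\tau)|\le|e|$. Applying convexity to their difference, we see that their initial derivatives differ by at most $2|e|/\tau$. Hence, as $\tau\to\infty$, the fields above converge to the unique bounded field with $J(0)=e$. This field depends continuously on the future-regular point $x$.

The bounded fields form a Lagrangian space and have $Q\le0$. If the future is sufficient, the nonzero ones have $Q(0)<0$. Together with the flow direction they span the space $E^s(x)$. The annihilator of $E^s(x)$ consists of the covectors $\omega(\eta,\cdot)$ with $\eta$ bounded.

In what follows, $U\Subset U'\subset M$ are small open sets. Every point of $U'$ has a free flight of length $2\ell<1$ in both time directions. At such a point,
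$$Q(\ell)\le0\quad\text{implies}\quad|J'(0)|\le|J(0)|/\ell. \tag{7.1}$$

**Lemma 7.2.** *Let $\delta$ be small, let $y\in U$ be future-regular, and let $\tau\ge1$ be a non-collision time. Suppose that $y$ has no singular $2\delta$-companion of duration $\tau$. Then there is a smooth unit vector field $V_\tau$ on the $\delta$-ball about $q(y)$, equal to $v(y)$ at the center, with $|DV_\tau|\le C$. After a time shift of at most $\delta$, the trajectory of each $(q,V_\tau(q))$ belongs to a $2\delta$-pencil at $y$ of duration $\tau$.*

**Proof.** Move $q$ along a radius, and require the trajectory to pass through the time-$\tau$ position of $y$. There are no conjugate points. So the implicit function theorem determines the initial velocity and the arrival time, as long as the trajectories stay regular.

The arrival time has a gradient of length one, and (7.1) bounds $DV_\tau$. Shifting all arrival times to $\tau$ gives a $2\delta$-pencil. If the continuation stopped, the limiting trajectory would be a singular companion. ∎

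**Proposition 7.3.** *Let the future of $x$ be regular and sufficient, and let $h>0$. There is a neighborhood $U$ of $x$ such that almost every $y\in U$ lies on a $C^1$ integral manifold $W^s(y)$ of $E^s$, consisting of future-regular points. Its inner radius $r(y)$ at $y$ satisfies the following.*

(i) *$\mu\{y\in U:r(y)<\delta\}\le C\delta$.*

(ii) *For every compact set $F\subset U$ of future-regular points,*
$$\inf_{O\supset F\text{ open}}\ \limsup_{\delta\to0}\ \delta^{-1}\mu\{y\in O:r(y)<\delta\}=0 .$$

*The trajectories starting on $W^s(y)$ stay within $h$ of that of $y$. They approach it exponentially after a time shift.*

**Proof.** Suppose that $y$ has no singular $2\delta$-companion. A subsequence of the fields $V_\tau$ converges uniformly as $\tau\to\infty$. The trajectories starting on the limiting graph are time shifts of companions, so they are regular. By the $2|e|/\tau$ estimate, the derivatives converge pointwise to those prescribed by $E^s$. Hence the limiting graph is a $C^1$ integral manifold. We take $W^s(y)$ to be such a graph with $\delta$ at least half of its largest admissible value, subject to a small fixed upper bound.

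By sufficiency and compactness, there are $t_0$ and $\theta_0<1$ such that $|J(t_0)|\le\theta_0|J(0)|$ for all fields over $U'$ with $Q(t_0)\le0$. Whenever the orbit of $y$ visits $U$, (7.1) keeps all members of a small pencil in $U'$.

Let $m(y,n)$ be the number of integers $j\in[0,n)$ with $S^jy\in U$. It follows that, from time $n$ on, a $2\delta$-pencil at $y$ is a pencil at $S^ny$ of size at most
$$C\delta\,\theta^{m(y,n)},\qquad\text{for a fixed }\theta<1. \tag{7.4}$$
Almost every $y\in U$ returns with positive frequency, so (7.4) gives exponential convergence of positions. The velocities converge exponentially too, since the free flights and cosines along a typical orbit are not exponentially small.

Suppose that $y$ has a $2\delta$-companion that is singular at a time $u\ge T$. With $n=\lfloor u-T\rfloor$, we get
$$S^ny\in\mathcal S(C\delta\theta^{m(y,n)},T).$$
For fixed $m$, the sets $S^n\{y\in U:m(y,n)=m\}$, $n\ge0$, are pairwise disjoint. Indeed, an earlier starting point on the same orbit has more visits. So the set of such $y$ has measure at most
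$$\sum_{m\ge0}\mu\big(\mathcal S(C\delta\theta^m,T)\big).$$

For (i), take $T=2$ and choose $U'$ so small that there is no singularity before time $3$. For (ii), take $T$ large and choose $O$ so small that there is no singularity near $O$ before time $T+1$. Proposition 6.2 gives both estimates. ∎

### Joining the leaves

**Lemma 7.5.** *Let $U$ be a Euclidean ball with center $x$, and let $f:U\to\{0,1\}$ be measurable. For each sign, suppose that we are given:*

- *a countable union $\Sigma^\pm$ of $C^1$ submanifolds of positive codimension;*
- *a continuous field of subspaces $E^\pm$ on $U\setminus\Sigma^\pm$;*
- *through almost every $y$, a $C^1$ integral manifold $W^\pm(y)\subset U\setminus\Sigma^\pm$ of $E^\pm$, with inner radius $r^\pm(y)$.*

*Assume the following.*

(a) *$x\notin\Sigma^+\cup\Sigma^-$, and $E^+(x)+E^-(x)$ is the whole space.*

(b) *At almost every point of each hypersurface in $\Sigma^\mp$, the field $E^\pm$ is defined and transversal to it.*

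(c) *Near $x$, the radii $r^\pm$ satisfy (i) of Proposition 7.3, and they satisfy (ii) for compact sets disjoint from $\Sigma^\pm$.*

(d) *Outside a null set, $f(y)=f(y')$ whenever $W^+(y)$ meets $W^-(y')$.*

*Then $f$ is almost everywhere constant near $x$.*

**Proof.** We work so close to $x$ that the fields $E^\pm$ are nearly constant. By (a), there is $C_1$ such that a plus-leaf and a minus-leaf intersect whenever they have inner radii at least $C_1|z-z'|$ about points $z$ and $z'$. Then (c) and (d) give
$$\int|f(y+e)-f(y)|\,dy\le C|e| .$$
So $f$ has bounded variation.

Let $F$ be compact and disjoint from $\Sigma^+$. Let $\xi$ be a smooth vector field with $|\xi|\le1$ that lies within $\kappa$ of $E^+$ on $F$. Take $y$ in a small neighborhood $O$ of $F$, with $r^+(y)\ge C\delta$.

Follow the projection of $\xi$ onto $E^+$ along $W^+(y)$ for time $\delta$. The endpoint is within $3\kappa\delta$ of $y+\delta\xi(y)$. So $f(y+\delta\xi(y))=f(y)$, unless $r^-(y+\delta\xi(y))<C\kappa\delta$. It follows that
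$$\int_O|f(y+\delta\xi(y))-f(y)|\,dy\le\big|\{y\in O:r^+(y)<C\delta\}\big|+C\kappa\delta .$$
Divide by $\delta$, let $\delta\to0$, and then shrink $O$. By (c), we obtain $|\xi\cdot Df|(F)\le C\kappa$.

Every continuous section of $E^+$ over $F$ can be approximated by smooth fields. Hence $Df$ annihilates $E^+$ outside $\Sigma^+$. By symmetry, it annihilates $E^-$ outside $\Sigma^-$. So $Df=0$ outside $\Sigma^+\cup\Sigma^-$.

On a hypersurface in $\Sigma^\mp$, the measure $Df$ is normal by (D), and it annihilates the transversal field $E^\pm$. So it vanishes there too. By (D), the lower-dimensional parts carry no mass. ∎

### Proof of Proposition 3.2

Suppose first that $B\cap U$ is nonempty and contained in a thin set, with $U$ open. A closed semi-algebraic set of codimension two separates no ball. So $B\cap U$ contains a point near which the thin set is a smooth hypersurface. The function $f$ has different values on its two sides, and this point lies in $B^*$.

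It remains to rule out an open set $U$ meeting $B$ such that every thin set is nowhere dense in $B\cap U$. In that case $B\cap U$ has a dense $G_\delta$ subset $B_0$ of generic points.

For a set of types $I$ and a rational $T$, consider the points of $B_0$ that hit only types in $I$ after time $T$. They form a closed subset of $B_0$. Choose a minimal set $I^+$ for which such a subset has nonempty interior, and shrink $U$ into that interior. By minimality and Baire's theorem, a residual set of points in $B_0$ hits every type in $I^+$ infinitely often.

Do the same for the past, obtaining $I^-$. Choose $x\in B_0$ in both residual sets. Increase $T$ so that (5.3) holds at the times $\pm T$, in the respective time directions. We shall verify the hypotheses of Lemma 7.5 at $x$, contradicting $x\in B$.

**Case 1: $I^+$ or $I^-$ is transitive.** The orbit of $x$ has a sufficient segment. Moving $x$ along its orbit, we may assume that this segment starts at time zero.

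Apply Proposition 7.3 at its beginning. Apply the time-reversed proposition at its end, and transport the resulting leaves to a neighborhood of $x$. Let $\Sigma^+$ and $\Sigma^-$ be the sets of points with singular future and singular past.

At $x$, the nonzero annihilators of $E^+$ have $Q<0$, while those of $E^-$ have $Q\ge0$. This gives (a). The signs in (2.3) give (b), and Proposition 7.3 gives (c). Condition (d) follows from Proposition 3.1 and (B).

**Case 2: neither $I^+$ nor $I^-$ is transitive.** Use the sub-billiard coordinates of $I^+$ near $S^Tx$. The velocities there lie outside $Z_{I^+}$. By (5.3), each factor point of $S^Tx$ has a regular, sufficient future.

Apply Proposition 7.3 in each factor. Define $W^+(y)$ near $y$ as
$$W^s(y_1)\times\dots\times W^s(y_k)\times\{\text{all nearby parameters}\},$$
and define $E^+$ accordingly. Let $\Sigma^+$ be the set of points with a singular future in some factor. Transport these objects to a neighborhood of $x$. Construct $W^-$, $E^-$ and $\Sigma^-$ from $I^-$ and $S^{-T}x$ in the same way. Condition (c) follows by Fubini's theorem.

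At time $T$, an annihilator of $E^+$ is a sum of annihilators of the spaces $E^s(y_j)$. It therefore has $Q\le0$, and at $S^Tx$ it has $Q<0$ unless it is zero. The normals of the hypersurfaces in $\Sigma^+$ have $Q<0$, by (2.3) in the factors. Since $Q$ is monotone, these inequalities persist back to time zero. The opposite inequalities hold for $E^-$ and $\Sigma^-$. This proves (a) and (b).

For (d), work again at time $T$. Let $(y_1,\dots,y_k)\in\mathcal Y$ and $y'\in W^+(y)$. Consider the point with the tuple of $y$ and the parameters of $y'$. By Lemma 4.1, its sub-billiard orbit enters $H_{I^+}$. If the leaves are chosen small, the sub-billiard trajectory of $y'$ stays within $h$ of that orbit, so it enters a deleted scatterer.

The orbit of $y'$ is regular in every factor. Hence all points near $y'$ enter that scatterer as well. No point of $S^TB_0$ can do so, since its sub-billiard orbit is its orbit in $\Omega$. As $B_0$ is dense in $B\cap U$, we conclude that $y'\notin B$.

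Thus almost every leaf $W^+(y)$ avoids $B$, and $f$ is constant on it. The same holds for $W^-(y)$. This proves (d). ∎

## §8. Non-Existence of the Separating Set. Part E: The Hypersurfaces Depend Only on the Velocity

**Proof of Proposition 3.3.** Suppose that $\eta'\ne0$ at a point of $B^*$. Then $Q(\eta)$ is strictly increasing along the orbit there. After a small time shift and, if necessary, a time reversal, we obtain $x\in B^*$ with $Q(\eta)>0$.

Choose neighborhoods $U\Subset U'$ of $x$ as in §7, with $B\cap U'=\{\Psi=0\}$ and $d\Psi_x=\omega(\eta,\cdot)$. Put $e=\eta/|\eta|$ at $x$. If $J=e$ and $\langle J,J'\rangle\le0$, then
$$\omega(\eta,J)\le-Q(\eta)/|\eta|<0 .$$
The graphs of Lemma 7.2 have bounded slopes. So, if $U'$ is small, $\Psi$ decreases at a uniformly positive rate along each of these graphs when $q$ moves in the direction $e$.

By (2.3), there is a compact set $F\subset B\cap U$ of positive area consisting of future-regular points. Fix an integer $m$ and a time $T\ge2$, both to be chosen below. Take a neighborhood $O\subset U$ of $F$ near which no singularity occurs before time $T+1$. Consider the layer
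$$Y_\delta=\{y\in O:\ \delta\le\Psi(y)\le2\delta\}.$$
For small $\delta$ we have $\mu(Y_\delta)\ge c_1\delta$, where $c_1>0$ does not depend on $m$ or $T$.

For almost every $y\in Y_\delta$, there is a first integer $\tau(y)\ge m$ with $S^{\tau(y)}y\in Y_\delta$. The map $(y,n)\mapsto S^ny$, $0\le n<\tau(y)$, is at most $m$-to-one. Indeed, two preimages of a point have values of $n$ differing by less than $m$. Hence, for any constant $C_2$,
$$\mu\{y\in Y_\delta:\ S^ny\in\mathcal S(C_2\delta,T)\text{ for some }n<\tau(y)\}\le m\,\mu(\mathcal S(C_2\delta,T)).$$
Given $m$ and $C_2$, Proposition 6.2 lets us choose $T$ large, and then $\delta$ small, so that the right side is less than $c_1\delta$.

Take a point $y\in Y_\delta$ outside this set, and put $\tau=\tau(y)$. It has no singular $C_2\delta$-companion of duration $\tau+\ell$. Choose $C_2$ large in terms of the rate of decrease of $\Psi$. The graph of Lemma 7.2 then reaches $B$. So there is a $C_2\delta$-pencil of duration $\tau+\ell$ joining $y$ to a point $y'\in B$.

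Convexity and (7.1) give, along this pencil,
$$|J(\tau)|\le\frac{\ell}{\tau+\ell}|J(0)|,\qquad|J'(\tau)|\le\frac{|J(\tau)|}{\ell}.$$
Hence $S^\tau y'$ is within $C\delta/m$ of $S^\tau y$, where $C$ does not depend on $m$. Since $S^\tau y'\in B\cap U'$, we get $\Psi(S^\tau y)\le C\delta/m$. For $m>C$ this contradicts $S^\tau y\in Y_\delta$. ∎

This completes the proof of the Theorem.

## §9. Concluding Remarks

**9.1 Non-transitive tables.** The Theorem also identifies the ergodic components of an arbitrary cylindric table. With the notation of 2.2, the flow is ergodic on almost every level set of $(a_1,\dots,a_k,v_0)$.

To see this, expand an invariant function in characters of the subtorus of $E_0$. The trivial component lifts to an invariant function on a product of mixing flows, so it is constant. The component of a character $\chi_0\neq0$ is an eigenfunction, with frequency $-\langle\chi_0,v_0\rangle$, of the flow with the same speeds and $v_0=0$. That flow has only countably many eigenvalues, so the component vanishes for almost every $v_0$.

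**9.2 Unequal radii in a box.** Corollary 1 requires a common radius, and we do not prove ergodicity without this assumption. For unequal radii, the centers range over boxes of different sizes. Unfolding then produces only pieces of cylinders, and the sub-billiards lose the translation symmetry used in §§4, 5 and 7.

## References

[A-F-P(2000)] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press.

[B-Ch-Sz-T(2002)] P. Bálint, N. Chernov, D. Szász, I. P. Tóth, Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem, *Ann. Henri Poincaré* 3.

[B-F-K(1998)] D. Burago, S. Ferleger, A. Kononenko, A geometric approach to semi-dispersing billiards, *Ergodic Theory Dynam. Systems* 18.

[B-T(2004)] P. Bálint, S. Troubetzkoy, Ergodicity of two hard balls in integrable polygons, arXiv:math/0310331.

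[C-H(1996)] N. Chernov, C. Haskell, Nonuniformly hyperbolic K-systems are Bernoulli, *Ergodic Theory Dynam. Systems* 16.

[Ch-Sim(2010)] N. Chernov, N. Simányi, Upgrading the Local Ergodic Theorem for planar semi-dispersing billiards, arXiv:0705.4125.

[K-B(1994)] A. Katok, K. Burns, Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems, *Ergodic Theory Dynam. Systems* 14.

[K-S(1986)] A. Katok, J.-M. Strelcyn, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222.

[K-S-Sz(1990)] A. Krámli, N. Simányi, D. Szász, A "transversal" fundamental theorem for semi-dispersing billiards, *Comm. Math. Phys.* 129.

[L-W(1995)] C. Liverani, M. Wojtkowski, Ergodicity in Hamiltonian systems, *Dynamics Reported* 4.

[OAI(2026)] OpenAI, Ergodicity of triangular billiards with an irrational angle, preprint, github.com/openai/math.

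[O-W(1998)] D. Ornstein, B. Weiss, On the Bernoulli nature of systems with some hyperbolic structure, *Ergodic Theory Dynam. Systems* 18.

[R-S(1961)] V. A. Rokhlin, Ya. G. Sinai, Construction and properties of invariant measurable partitions, *Dokl. Akad. Nauk SSSR* 141.

[Sim(1992)] N. Simányi, The K-property of N billiard balls I, *Invent. Math.* 108.

[Sim(1999)] N. Simányi, Ergodicity of hard spheres in a box, arXiv:math/9703213.

[Sim(2002-A)] N. Simányi, The complete hyperbolicity of cylindric billiards, arXiv:math/9906139.

[Sim(2002-B)] N. Simányi, Proving the ergodic hypothesis for billiards with disjoint cylindric scatterers, arXiv:math/0207223.

[Sim(2003)] N. Simányi, Proof of the Boltzmann–Sinai ergodic hypothesis for typical hard disk systems, *Invent. Math.* 154.

[Sim(2004)] N. Simányi, Proof of the ergodic hypothesis for typical hard ball systems, *Ann. Henri Poincaré* 5.

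[Sim(2009)] N. Simányi, Conditional proof of the Boltzmann–Sinai ergodic hypothesis, *Invent. Math.* 177.

[Sim(2013)] N. Simányi, Singularities and non-hyperbolic manifolds do not coincide, *Nonlinearity* 26.

[Sin(1970)] Ya. G. Sinai, Dynamical systems with elastic reflections, *Russian Math. Surveys* 25.

[S-Ch(1987)] Ya. G. Sinai, N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* 42.

[S-Sz(2000)] N. Simányi, D. Szász, Non-integrability of cylindric billiards and transitive Lie group actions, *Ergodic Theory Dynam. Systems* 20.

[Sm(2026)] G. Smirnov, First integrals of dense hard-ball gases, arXiv:2608.29694.

[Sz(1994)] D. Szász, The K-property of "orthogonal" cylindric billiards, *Comm. Math. Phys.* 160.

[Y-C(2004)] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834.
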